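\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\mult}{\operatorname{mult}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Seshadri constants on powers of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $E$ be a complex elliptic curve with transcendental $j$-invariant. We determine the Seshadri constant of every ample line bundle on $E^n$, for every $n$: it is the minimum of the associated quadratic form on $\Z^n\setminus\{0\}$. This extends to all dimensions a theorem proved by Bauer and Schulz for $n=2$. The main step is an asymptotically sharp bound for the degree of a hypersurface through all the lattice points of a large ellipsoid.
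\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective variety, $x$ a point of $X$ and $L$ an ample line bundle. The Seshadri constant of $L$ at $x$, introduced by Demailly \cite{De}, is
$$\eps(L,x)=\inf_{C\ni x}\frac{L\cdot C}{\mult_x C},$$
where $C$ runs through the irreducible curves containing $x$. To know it for all $L$ is to know the nef cone of the blow-up of $X$ at $x$. Any curve gives an upper bound. Exact values are rare, because a lower bound has to take account of all curves at once.

On an abelian variety the constant does not depend on $x$, and we write it $\eps(L)$. Nakamaye \cite{N} proved that $\eps(L)\geq 1$ and described the case of equality. Lazarsfeld \cite{L1} bounded $\eps(L)$ from below in terms of the shortest period. For abelian surfaces there are complete answers in several cases, such as Picard number one \cite{B}. In higher dimension, exact values are known for special polarizations, notably for principally polarized threefolds \cite{BSz} and for some Jacobians \cite{K}. Under numerical hypotheses, the computation can also be reduced to an abelian subvariety \cite{O}.

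The powers $E^n$ of an elliptic curve without complex multiplication are a basic test case. Their ample line bundles correspond to the positive definite integral quadratic forms in $n$ variables, so that every integral lattice gives a polarized abelian variety. Bauer and Schulz \cite{BS} treated $n=2$, and found that $\eps(L)$ is always computed by an elliptic curve. Their argument rests on the intersection theory of curves on a surface, and leaves the following question open.
\begin{center}
Are the Seshadri constants of $E^n$ computed by elliptic curves for all $n$?
\end{center}
For very general $E$, Lazarsfeld's bound shows that this is true up to a factor $\pi/(2\sqrt3)\approx 0.907$, as we explain in Section \ref{statement}. We know of no better earlier estimate valid for all $L$ and $n$.

We answer the question for all elliptic curves that are not defined over a number field.

\begin{thm}
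Let $E$ be a complex elliptic curve with transcendental $j$-invariant, and let $L$ be an ample line bundle on $E^n$. Then $\eps(L)$ is the least degree with respect to $L$ of an elliptic curve in $E^n$.
\end{thm}

When $j(E)$ is algebraic and $n\geq 3$, we do not prove the equality. We obtain it only up to a factor which tends to $1$ as $E$ varies, uniformly in $L$ (Corollary \ref{algebraic}).

Seshadri constants do not change when an automorphism of $\C$ is applied to the variety, but periods do. We use this to move $E$ close to the cusp, where theta functions become monomials. The problem then becomes one of polynomial interpolation on the lattice points of an ellipsoid, which we solve by potential theory.

Bounding Seshadri constants by a toric degeneration is a known method; see Ito \cite{I}. For the interpolation problem, we study a polynomial near the maximum of a weighted modulus. This idea is standard in weighted potential theory \cite{ST}, and it is used for plank problems in \cite{GKP}. We combine it with Beurling's method of weak limits from sampling theory \cite{Beu}. The new point is that one radial weight gives the optimal estimate along all lines at once (Lemma \ref{growth}).

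\section{Statement of the theorem}\label{statement}

Let $E$ be a complex elliptic curve without complex multiplication, and let $A=E^n$. A vector $v\in\Z^n$ defines a homomorphism
$$\iota_v:E\to A,\qquad x\mapsto (v_1x,\ldots,v_nx).$$
If $v$ is primitive, then $\iota_v$ is an embedding, whose image we denote by $E_v$. These are all the elliptic curves through the origin of $A$.

For a line bundle $L$ on $A$, put $Q_L(v)=\deg\iota_v^*L$. The N\'eron--Severi group of $A$ is the group of symmetric homomorphisms from $A$ to its dual, and $\mathrm{End}(E)=\Z$. Hence $L\mapsto Q_L$ identifies this group with the group of quadratic forms $Q(v)=\langle Mv,v\rangle$, where $M$ is a symmetric matrix with integer entries and $\langle\ ,\ \rangle$ is the standard bilinear pairing. The bundle $L$ is ample if and only if $Q_L$ is positive definite. For a positive definite form $Q$, we write
$$\mu(Q)=\min_{v\in\Z^n\setminus\{0\}}Q(v).$$
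The curve $E_v$ is smooth and has degree $Q_L(v)$. Therefore $\mu(Q_L)$ is the least degree of an elliptic curve in $A$, and
\begin{equation}\label{upper}
\eps(L)\leq\mu(Q_L).
\end{equation}

\begin{thm}\label{main}
Assume that $j(E)$ is transcendental. Then $\eps(L)=\mu(Q_L)$ for every $n\geq1$ and every ample line bundle $L$ on $E^n$.
\end{thm}

In particular, these Seshadri constants are integers. The lattice $E_8$ gives a principal polarization of $E^8$ with $\eps=2$, and the Leech lattice gives a principal polarization of $E^{24}$ with $\eps=4$. In general, computing $\eps(L)$ from $Q_L$ is the shortest vector problem, which is NP-hard for randomized reductions \cite{Aj}.

For comparison, the bound of \cite{L1} is $\eps(L)\geq\frac{\pi}{4}m$, where $m$ is the least value on a nonzero period of the Hermitian form of $L$. For the form $Q$ and the hexagonal elliptic curve, one finds $m=\frac{2}{\sqrt3}\mu(Q)$. By semicontinuity, this gives $\eps(L)\geq\frac{\pi}{2\sqrt3}\mu(Q_L)$ for very general $E$.

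\bigskip

Let $n\geq2$, let $\beta:\widetilde A\to A$ be the blow-up of the origin, and let $F$ be the exceptional divisor. We denote by $(Q,t)$ the real divisor class $\beta^*L-tF$, where $L$ is the real class with quadratic form $Q$.

\begin{cor}\label{cones}
Assume that $j(E)$ is transcendental. The class $(Q,t)$ is nef if and only if
$$0\leq t\leq Q(v)\quad\text{for all } v\in\Z^n\setminus\{0\}.$$
The closed cone of curves of $\widetilde A$ is the closed convex cone generated by a line in $F$ and the strict transforms of the curves $E_v$.
\end{cor}

The slice $t=1$ of the nef cone is thus the Ryshkov polyhedron of the geometry of numbers, whose vertices are the perfect forms of minimum $1$ (see \cite{Sch}). The finiteness of perfect forms gives the following statement, which applies to curves defined over number fields.

\begin{cor}\label{algebraic}
Let $n\geq1$ and $\delta>0$. For all but finitely many isomorphism classes of elliptic curves $E$ without complex multiplication, every ample line bundle $L$ on $E^n$ satisfies
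$$(1-\delta)\mu(Q_L)\leq\eps(L)\leq\mu(Q_L).$$
\end{cor}

\section{Proof of the theorem}

The proof has two independent parts. Proposition \ref{theta} reduces the lower bound, for curves near the cusp, to a statement about polynomials. Proposition \ref{ball} proves that statement. We combine them in \ref{end}, and deduce the corollaries in \ref{cors}. Polynomials have complex coefficients throughout.

\subsection{Theta functions near the cusp}

Fix a positive definite symmetric matrix $M$ with integer entries, and put
$$Q(v)=\langle Mv,v\rangle,\qquad Q^*(a)=\langle M^{-1}a,a\rangle,\qquad \mu=\mu(Q).$$
For $\tau$ in the upper half-plane, let $E_\tau=\C/(\Z+\tau\Z)$. Let $L_\tau$ be the line bundle on $E_\tau^n=\C^n/(\Z^n+\tau\Z^n)$ such that the sections of $L_\tau^{k}$ are the entire functions $\theta$ with
\begin{equation}\label{automorphy}
\theta(z+u)=\theta(z),\qquad \theta(z+\tau u)=e^{-\pi i\tau kQ(u)-2\pi ik\langle Mu,z\rangle}\,\theta(z)
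\end{equation}
for all $u\in\Z^n$. Restricting the factor of automorphy to the line $\C v$ shows that $\deg\iota_v^*L_\tau=Q(v)$.

\begin{prop}\label{theta}
Let $k$ and $s$ be positive integers. Assume that no nonzero polynomial of degree at most $s$ vanishes on the finite set
$$S_k=\{a\in\Z^n \;:\; 4Q^*(a)<k^2\mu\}.$$
Then $\eps(L_\tau)\geq s/k$ whenever $\im\tau$ is large enough.
\end{prop}

\begin{proof}
For $a\in S_k$ and $v\in\Z^n$, put $N_a(v)=kQ(v)+2\langle a,v\rangle$, and consider the series
$$\theta_a(z)=\sum_{v\in\Z^n}\exp\big(\pi i\tau N_a(v)+2\pi i\langle a+kMv,z\rangle\big).$$
It converges locally uniformly on $\C^n$. It satisfies (\ref{automorphy}), because
$$N_a(v)+2\langle a+kMv,u\rangle=N_a(v+u)-kQ(u).$$
So $\theta_a$ is a section of $L_\tau^k$.

If $v\neq0$, the Cauchy--Schwarz inequality gives
$$2|\langle a,v\rangle|\leq2\sqrt{Q^*(a)Q(v)}<k\sqrt{\mu Q(v)}\leq kQ(v).$$
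Hence $N_a(v)$ is a positive integer. For $\im\tau\geq1$, the sum of the terms with $v\neq0$ is therefore $O(e^{-\pi\im\tau})$, uniformly for $z$ in a compact set. As $\im\tau\to\infty$, the function $\theta_a$ thus converges locally uniformly to $e^{2\pi i\langle a,z\rangle}$, and so do its derivatives.

A linear form on the space of $s$-jets at $0$ can be written
$$f\mapsto \Big(P\Big(\frac{1}{2\pi i}\frac{\partial}{\partial z}\Big)f\Big)(0),$$
with $P$ a polynomial of degree at most $s$. Its value on $e^{2\pi i\langle a,z\rangle}$ is $P(a)$. By our assumption, the jets of these exponentials, for $a\in S_k$, span the space of $s$-jets. This is an open condition. So for large $\im\tau$, every $s$-jet at the origin is the jet of a section of $L_\tau^k$.

Let $C$ be an irreducible curve through the origin. Choose a homogeneous polynomial of degree $s$ that does not vanish identically on the tangent cone of $C$, and a section of $L_\tau^k$ with this polynomial as its $s$-jet. The section has multiplicity $s$ at the origin and does not vanish identically on $C$. Hence $kL_\tau\cdot C\geq s\mult_0C$.
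\end{proof}

\subsection{The lattice points of a ball}

In this subsection, $\R^n$ has its Euclidean norm. Let $\Gamma\subset\R^n$ be a lattice, let
$$\Gamma^*=\{\xi\in\R^n \;:\; \langle\xi,\gamma\rangle\in\Z\text{ for all }\gamma\in\Gamma\}$$
be its dual, and let $\lambda$ be the length of a shortest nonzero vector $\xi$ of $\Gamma^*$. The points of $\Gamma$ in a closed ball of radius $R$ lie on at most $2\lambda R+1$ level hyperplanes of $\xi$. Asymptotically, no hypersurface does better.

\begin{prop}\label{ball}
Let $0<c<2\lambda$. If $R$ is large enough, no nonzero polynomial of degree at most $cR$ vanishes at all the points of $\Gamma$ in a closed ball of radius $R$.
\end{prop}

We first introduce the weight. Fix $\rho$ with $c/2<\rho<\lambda$. Since $c<2\rho$, there are $r<1$ and an even Lipschitz function $\varphi:\R\to[0,\rho]$, supported in $[-r,r]$, with $\int_\R\varphi=c$. For $w\in\C$ and $x\in\R^n$, put
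$$g(w)=\int_\R\log|w-a|\,\varphi(a)\,da,\qquad V(x)=g(|x|).$$
The function $g$ is continuous on $\C$, because $\varphi$ is bounded. It is harmonic outside $[-r,r]$, and $g(w)=c\log|w|+o(1)$ at infinity. Its restriction to $\R$ is even. That restriction is also of class $C^1$, since its derivative is the convolution of $\log|\cdot|$ with the bounded, compactly supported function $\varphi'$. In particular $g'(0)=0$, and $V$ is of class $C^1$ on $\R^n$.

Proposition \ref{ball} will follow from two lemmas. The first one says that a polynomial dominated by this weight grows at a controlled rate in every imaginary direction.

\begin{lem}\label{growth}
Let $R>0$, let $p$ be a polynomial on $\C^n$ of degree at most $cR$, and put $u=R^{-1}\log|p|$. Assume that $u(x)\leq V(x)$ for all $x\in\R^n$ with $|x|\leq r$. Then
$$u(x+iy)\leq V(x)+\pi\rho|y|\qquad\text{for all }x,y\in\R^n.$$
\end{lem}

The second one is the uniqueness part of the classical sampling theorem.

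\begin{lem}\label{sampling}
Let $f$ be an entire function on $\C^n$ with $|f(x+iy)|\leq e^{\pi\rho|y|}$ for all $x,y\in\R^n$. If $f$ vanishes on $b+\Gamma$ for some $b\in\R^n$, then $f=0$.
\end{lem}

\subsubsection{Proof of Lemma \ref{growth}}

\begin{proof}
We treat the real points first, and then work on one complex line at a time. The constant $-\infty$ is allowed as a subharmonic function.

\paragraph{Real points.}
Let $e\in\R^n$ be a unit vector. The function $w\mapsto u(we)-g(w)$ is upper semicontinuous on $\C$, subharmonic outside $[-r,r]$, and nonpositive on $[-r,r]$. It is bounded above near infinity, because $\deg p\leq cR$. By the maximum principle on the complement of $[-r,r]$ in the Riemann sphere, it is nonpositive everywhere. Taking $w$ real, we get $u\leq V$ on all of $\R^n$.

\paragraph{A harmonic majorant.}
Now let $y\neq0$. Put $e=y/|y|$, and write $x=x'+t_0e$ with $x'$ orthogonal to $e$. Let $h=|x'|$. Since $\varphi$ is even, we have for real $t$
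$$V(x'+te)=\int_0^\infty\log|t^2+h^2-a^2|\,\varphi(a)\,da.$$
For $a\geq0$, define two points of the closed lower half-plane by
$$\begin{array}{ll}
\alpha_a=\sqrt{a^2-h^2},\quad \alpha'_a=-\sqrt{a^2-h^2}&\quad\text{if }a\geq h,\\[3pt]
\alpha_a=\alpha'_a=-i\sqrt{h^2-a^2}&\quad\text{if }a<h.
\end{array}$$
In both cases $|t-\alpha_a|\,|t-\alpha'_a|=|t^2+h^2-a^2|$ for real $t$. For $\im w\geq0$, put
$$H(w)=\int_0^\infty\big(\log|w-\alpha_a|+\log|w-\alpha'_a|\big)\,\varphi(a)\,da.$$
This function is harmonic for $\im w>0$, and $H(w)=c\log|w|+o(1)$ at infinity. For fixed real $t$, the integrand at $w=t+is$ is nondecreasing in $s\geq0$. By monotone convergence, $H(t+is)$ decreases to $H(t)=V(x'+te)$ as $s$ decreases to $0$.

The function $w\mapsto u(x'+we)-H(w)$ is subharmonic on the open upper half-plane. It is at most $u(x'+we)-V(x'+(\re w)e)$. So it is bounded above on bounded sets, and by the first step its upper limit at each real point is nonpositive. It is also bounded above near infinity. By the Phragm\'en--Lindel\"of principle, it is nonpositive. In particular,
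\begin{equation}\label{majorant}
u(x+iy)\leq H(t_0+i|y|).
\end{equation}

\paragraph{The slope of the majorant.}
For $w=t+is$ with $s>0$, we have
$$\frac{\partial H}{\partial s}(w)=\int_0^\infty-\im\Big(\frac1{w-\alpha_a}+\frac1{w-\alpha'_a}\Big)\,\varphi(a)\,da.$$
The factor in front of $\varphi(a)$ is positive, and $\varphi\leq\rho$. Hence
$$\frac{\partial H}{\partial s}(w)\leq-\rho\,\im I(w),\qquad\text{where}\quad I(w)=\int_0^\infty\Big(\frac1{w-\alpha_a}+\frac1{w-\alpha'_a}\Big)\,da.$$
For $a\geq h$, the last integrand equals $2w/(w^2+h^2-a^2)$. So the integral converges locally uniformly, and $I$ is holomorphic on the upper half-plane.

We claim that $I(w)=-i\pi$, whatever the value of $h$. It is enough to check this for $w=is$ with $s>h$. Put $\kappa=\sqrt{s^2-h^2}$. For $a\geq h$, the integrand is $-2is/(\kappa^2+a^2)$. For $a<h$, it is
$$\frac{-2i}{s+\sqrt{h^2-a^2}}=-2i\,\frac{s-\sqrt{h^2-a^2}}{\kappa^2+a^2}.$$
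Therefore
$$I(is)=-2i\left(\frac{\pi s}{2\kappa}-\int_0^h\frac{\sqrt{h^2-a^2}}{\kappa^2+a^2}\,da\right).$$
The substitution $a=h\sin\psi$ gives
$$\int_0^h\frac{\sqrt{h^2-a^2}}{\kappa^2+a^2}\,da=\int_0^{\pi/2}\Big(\frac{s^2}{\kappa^2+h^2\sin^2\psi}-1\Big)\,d\psi=\frac{\pi s}{2\kappa}-\frac\pi2,$$
and this formula also holds when $h=0$. The claim follows.

We have shown that $\partial H/\partial s\leq\pi\rho$. Integrating along a vertical segment, we get $H(t_0+i|y|)\leq V(x)+\pi\rho|y|$. With (\ref{majorant}), this proves the lemma.
\end{proof}

\subsubsection{Proof of Lemma \ref{sampling}}

\begin{proof}
After a real translation, we may assume that $b=0$. We use the Fourier transform $\widehat\chi(z)=\int\chi(\xi)e^{-2\pi i\langle\xi,z\rangle}d\xi$.

Choose $\eta>0$ with $\rho/2+\eta<\lambda/2$, and a nonzero smooth function $\chi_0$ supported in the ball $|\xi|\leq\eta$. The entire function $G=f\,\widehat{\chi_0}$ satisfies, for every $N$, an estimate
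$$|G(z)|\leq C_N(1+|z|)^{-N}e^{2\pi(\rho/2+\eta)|\im z|}.$$
By the Paley--Wiener theorem \cite[Theorem 7.3.1]{H}, we have $G=\widehat\chi$ for a smooth function $\chi$ supported in the ball $|\xi|\leq\rho/2+\eta$.

Up to a constant factor, the Fourier coefficients of the $\Gamma^*$-periodic function $\sum_{\zeta\in\Gamma^*}\chi(\xi+\zeta)$ are the numbers $G(\gamma)$, for $\gamma\in\Gamma$. They vanish, so this function is zero. The terms of the sum have disjoint supports, by the choice of $\eta$. Hence $\chi=0$, so $G=0$, and $f=0$.
\end{proof}

\subsubsection{Proof of Proposition \ref{ball}}

\begin{proof}
Suppose that the statement fails for a sequence of radii $R\to\infty$. Translate the centers of the balls to the origin. For each $R$ in the sequence, we then have a translate $\Gamma_R$ of $\Gamma$ and a nonzero polynomial $P_R$ of degree at most $cR$, which vanishes at all points of $\Gamma_R$ of norm at most $R$.

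Multiply $P_R$ by a constant so that
$$\max_{x\in\R^n,\ |x|\leq r}|P_R(Rx)|\,e^{-RV(x)}=1,$$
and let $x_R$ be a point at which the maximum is attained. Lemma \ref{growth}, applied to $p(z)=P_R(Rz)$, gives
$$|P_R(Rx_R+x+iy)|\leq\exp\big(RV(x_R+x/R)+\pi\rho|y|\big)$$
for all $x,y\in\R^n$. Consider the entire functions
$$f_R(z)=P_R(Rx_R+z)\,\exp\big(-RV(x_R)-\langle\nabla V(x_R),z\rangle\big).$$
They satisfy $|f_R(0)|=1$ and $|f_R(x+iy)|\leq\exp(\omega_R(x)+\pi\rho|y|)$, where
$$\omega_R(x)=R\big(V(x_R+x/R)-V(x_R)\big)-\langle\nabla V(x_R),x\rangle.$$
Since $\nabla V$ is uniformly continuous on the closed unit ball, $\omega_R$ tends to $0$ uniformly on compact sets. By Montel's theorem, a subsequence of the $f_R$ converges locally uniformly to an entire function $f$ with
$$|f(0)|=1,\qquad|f(x+iy)|\leq e^{\pi\rho|y|}.$$

Choose $b_R$ in a fixed bounded subset of $\R^n$ such that $Rx_R+b_R\in\Gamma_R$. Passing to a further subsequence, we may assume that $b_R$ converges to some $b$. Let $\gamma\in\Gamma$. The point $Rx_R+b_R+\gamma$ belongs to $\Gamma_R$. Its norm is at most $rR+O(1)$, which is less than $R$ for large $R$. Hence $f_R(b_R+\gamma)=0$ for large $R$, and $f(b+\gamma)=0$.

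By Lemma \ref{sampling}, $f=0$. This contradicts $|f(0)|=1$.
\end{proof}

\paragraph{Remark.}
The Seshadri constant of a polarized toric variety at a point of the open orbit is at most the lattice width of its polytope, as one sees from the closures of one-parameter subgroups. The two numbers are comparable up to a factor depending on the dimension \cite{AI}. Proposition \ref{ball} and the last two paragraphs of the proof of Proposition \ref{theta} show that they are equal whenever the polytope contains an ellipsoid of the same lattice width.

\subsection{Conjugating the elliptic curve}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Q=Q_L$ and $\mu=\mu(Q)$. In view of (\ref{upper}), it is enough to show that $\eps(L)\geq t$ for every real $t$ with $0<t<\mu$.

Give $\R^n$ the Euclidean norm $\sqrt{Q^*}$, and take $\Gamma=\Z^n$. The dual lattice consists of the linear forms $a\mapsto\langle a,v\rangle$ with $v\in\Z^n$, and such a form has norm $\sqrt{Q(v)}$. Thus $\lambda=\sqrt\mu$. Apply Proposition \ref{ball} with
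$$c=2\sqrt t<2\lambda,\qquad R=\tfrac12k\sqrt t.$$
The lattice points of the closed ball of radius $R$ centered at $0$ belong to $S_k$, and $cR=kt$. So for every large integer $k$, no nonzero polynomial of degree at most $s=\lfloor kt\rfloor$ vanishes on $S_k$.

Fix such a $k$. By Proposition \ref{theta}, there is $T$ such that $\eps(L_\tau)\geq s/k$ for $\im\tau\geq T$. The function $j$ takes uncountably many values on this region, so we can choose $\tau$ in it with $j(E_\tau)$ transcendental. There is then an automorphism $\sigma$ of the field $\C$ with $\sigma(j(E))=j(E_\tau)$. The conjugate curve $E^\sigma=E\otimes_{\C,\sigma}\C$ is isomorphic to $E_\tau$, and we identify $A^\sigma$ with $E_\tau^n$ accordingly.

The projection $A^\sigma\to A$ is an isomorphism of abstract schemes. It induces a bijection between the irreducible curves through the origin, which preserves degrees and multiplicities. Hence $\eps(L^\sigma)=\eps(L)$. The homomorphisms $\iota_v$ are compatible with conjugation, so $Q_{L^\sigma}=Q$. As $E_\tau$ has no complex multiplication, $L^\sigma$ is numerically equivalent to $L_\tau$. We conclude that
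$$\eps(L)=\eps(L_\tau)\geq\frac{\lfloor kt\rfloor}{k}.$$
The left-hand side does not depend on $k$. Letting $k$ tend to infinity gives $\eps(L)\geq t$.
\end{proof}

\subsection{The nef cone of the blow-up}\label{cors}

We use the standard fact that, for $L$ ample and $t\geq0$, the class $\beta^*L-tF$ is nef if and only if $t\leq\eps(L)$ \cite[\S5.1]{L2}.

\begin{proof}[Proof of Corollary \ref{cones}]
The class $(Q,t)$ has degree $t$ on a line in $F$, and degree $Q(v)-t$ on the strict transform of $E_v$. So the inequalities are necessary; those for non-primitive vectors follow from the others.

Conversely, suppose that they hold. Then $Q$ is positive semidefinite, and it is a limit of positive definite forms $Q'$ with rational coefficients such that $Q'\geq Q$. These satisfy $\mu(Q')\geq t$. Theorem \ref{main}, applied to an integral multiple of $Q'$, shows that $(Q',t)$ is nef. Hence so is the limit $(Q,t)$. The statement on curves follows by duality.
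\end{proof}

\begin{proof}[Proof of Corollary \ref{algebraic}]
The case $n=1$ is trivial. We assume that $n\geq2$, and that $\delta$ is rational and less than $1$. Let $\mathcal R$ be the set of real quadratic forms $Q$ with $Q(v)\geq1$ for all nonzero $v\in\Z^n$. We have to show that, for all but finitely many $E$ without complex multiplication, $(Q,1-\delta)$ is nef for every $Q\in\mathcal R$.

The set $\mathcal R$ is closed and convex, and contains no line. Its recession cone is the cone of positive semidefinite forms. Every element of $\mathcal R$ is therefore the sum of a convex combination of extreme points and a positive semidefinite form \cite[Theorem 18.5]{R}. The elements of $\mathcal R$ are positive definite, by Minkowski's convex body theorem. The extreme points are the perfect forms of minimum $1$, that is, the forms determined by the equations $Q(v)=1$ which they satisfy. They are rational, and by Voronoi's theorem they fall into finitely many orbits under $\mathrm{GL}_n(\Z)$ (see \cite[Chapter 3]{Sch}). Let $Q_1,\ldots,Q_m$ be representatives of the orbits.

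Consider the Legendre family of elliptic curves over $\mathbb P^1\setminus\{0,1,\infty\}$. Take its $n$-th fiber power, and blow up the zero section. Every rational quadratic form is a rational combination of the forms $v_i^2$ and $(v_i+v_l)^2$. These correspond to the pull-backs of the zero section of the Legendre family by the homomorphisms $x_i$ and $x_i+x_l$. The classes $(Q_i,1-\delta)$ are thus induced by divisors with rational coefficients on the total space.

On a fiber with transcendental parameter, these classes lie in the interior of the nef cone by Corollary \ref{cones}, so they are ample. Ampleness is a Zariski open condition in families \cite[Theorem 1.2.17]{L2}. Hence they are ample on all but finitely many fibers.

Let $E$ be a curve without complex multiplication that corresponds to such a fiber. The group $\mathrm{GL}_n(\Z)$ acts on $\widetilde A$, so $(Q,1-\delta)$ is ample for every extreme point $Q$ of $\mathcal R$. The class $(Q,0)$ is nef when $Q$ is positive semidefinite. By convexity, $(Q,1-\delta)$ is nef for every $Q\in\mathcal R$.
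\end{proof}

\begin{thebibliography}{99}

\bibitem{Aj} M. Ajtai, The shortest vector problem in $L_2$ is NP-hard for randomized reductions, \emph{Proc. 30th ACM Symposium on Theory of Computing} (1998).

\bibitem{AI} F. Ambro, A. Ito, Successive minima of line bundles, \emph{Adv. Math.} 365 (2020).

\bibitem{B} Th. Bauer, Seshadri constants on algebraic surfaces, \emph{Math. Ann.} 313 (1999).

\bibitem{BS} Th. Bauer, C. Schulz, Seshadri constants on the self-product of an elliptic curve, \emph{J. Algebra} 320 (2008).

\bibitem{BSz} Th. Bauer, T. Szemberg, Local positivity of principally polarized abelian threefolds, \emph{J. Reine Angew. Math.} 531 (2001).

\bibitem{Beu} A. Beurling, Balayage of Fourier--Stieltjes transforms, in \emph{The collected works of Arne Beurling}, vol. 2, Birkh\"auser, 1989.

\bibitem{De} J.-P. Demailly, Singular Hermitian metrics on positive line bundles, in \emph{Complex algebraic varieties (Bayreuth, 1990)}, Lecture Notes in Math. 1507, Springer, 1992.

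\bibitem{GKP} A. Glazyrin, R. Karasev, A. Polyanskii, Covering by planks and avoiding zeros of polynomial mappings, \emph{Int. Math. Res. Not.} (2023).

\bibitem{H} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{I} A. Ito, Seshadri constants via toric degenerations, \emph{J. Reine Angew. Math.} 695 (2014).

\bibitem{K} J. Kong, Seshadri constants on Jacobian of curves, \emph{Trans. Amer. Math. Soc.} 355 (2003).

\bibitem{L1} R. Lazarsfeld, Lengths of periods and Seshadri constants of abelian varieties, \emph{Math. Res. Lett.} 3 (1996).

\bibitem{L2} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{N} M. Nakamaye, Seshadri constants on abelian varieties, \emph{Amer. J. Math.} 118 (1996).

\bibitem{O} R. Ohta, On Seshadri constants of non-simple abelian varieties, arXiv preprint (2019).

\bibitem{R} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

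\bibitem{ST} E. B. Saff, V. Totik, \emph{Logarithmic potentials with external fields}, Springer, 1997.

\bibitem{Sch} A. Sch\"urmann, \emph{Computational geometry of positive definite quadratic forms}, University Lecture Series 48, Amer. Math. Soc., 2009.

\end{thebibliography}

\end{document}
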